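\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fil}{Fil}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\V}{\mathbb{V}}
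\newcommand{\bL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\Ch}{\mathrm{Ch}}

\title{Integral canonical models of varieties with a large local system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a normal quasiprojective variety carrying a large nonextendable complex local system has integral canonical models at all sufficiently large primes. Bakker, Shankar and Tsimerman proved this for Shimura varieties and for period images of geometric families. Here the local system need not come from geometry, nor underlie a variation of Hodge structures. The extension property is obtained for all regular test schemes whose ramification is below a fixed multiple of $p$. In particular, smooth projective varieties with a large local system have N\'eron models at almost all primes.
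\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The question behind this paper is the following.
\vskip1em
\textit{Which varieties over a number field have, at almost all places, an integral model characterized by an extension property for morphisms?}
\vskip1em

Abelian varieties do, since an abelian scheme is the N\'eron model of its generic fiber. The same holds for any smooth proper model whose geometric special fiber has no rational curves \cite{GLL}. This criterion does not reach Shimura varieties, whose reductions often contain rational curves for infinitely many $p$. Integral canonical models were constructed by Kisin \cite{Kis} for Shimura varieties of abelian type, and by Bakker--Shankar--Tsimerman \cite{BST} for all Shimura varieties at almost all places. The latter authors also treat images of period maps of smooth projective families.

The proof in \cite{BST} requires a crystalline local system whose Fontaine--Laffaille module has ample Griffiths bundle. This arithmetic input is not known to exist for a general integral variation of Hodge structures. We show that a hypothesis on the topological fundamental group is enough.

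\subsection{The extension property}

An \emph{unramified base} is a henselian discrete valuation ring $\cO$ of characteristic zero, with perfect residue field, in which a prime $p$ is a uniformizer. A \emph{test scheme} is a regular noetherian scheme $\cT$ flat over $\cO$. Its ramification is
\[e(\cT)=\sup\{e : p\in\fm_x^e\text{ for some }x\in\cT\}.\]
If $\cT$ is smooth over a discrete valuation ring of absolute ramification index $e$, then $e(\cT)\le e$. If it is semistable of relative dimension $n$, then $e(\cT)\le e(n+1)$.

\begin{definition}
Let $\cY$ be a separated $\cO$-scheme of finite type, $\cT$ a test scheme, and $f:\cT[1/p]\to\cY$ an $\cO$-morphism.
\begin{enumerate}
\item $f$ is \emph{admissible} if the pull-back of every finite \'etale cover of $\cY$ extends to a finite \'etale cover of $\cT$.
\item $f$ is \emph{bounded} if for every discrete valuation ring $R$ of mixed characteristic and every $\Spec R\to\cT$, the induced point of $\cY(\Frac R)$ lies in $\cY(R)$.
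\end{enumerate}
\end{definition}

Following \cite[Definition 2.15]{BST}, a normal quasiprojective flat $\cO$-scheme is an \emph{integral canonical model} if it has a uniform resolution and every admissible morphism from the generic fiber of a smooth $\cO$-scheme extends. The first condition holds for smooth models, and at almost all places for any global model \cite[Lemma 2.14]{BST}.

\begin{definition}
A complex local system on a normal complex variety $Y$ is \emph{large} if its pull-back along every nonconstant morphism $C\to Y$ from a smooth connected curve has infinite monodromy. It is \emph{nonextendable} if, for every such morphism, the local monodromy is infinite at each puncture of $C$ across which the morphism does not extend. An $\ell$-adic local system on a scheme over a domain of characteristic zero is \emph{geometrically nonextendable} if the second condition holds on the geometric generic fiber.
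\end{definition}

On a proper variety every local system is nonextendable.

\subsection{Main results}

\begin{theorem}\label{main}
Let $Y$ be a normal quasiprojective variety over a number field $E\subset\bC$, and assume that $Y_\bC$ carries a large nonextendable complex local system. Let $\cY$ be any model of $Y$ over some $\cO_E[1/N]$. There is a constant $c$ such that the following hold for almost all finite places $v$, where $p$ is the prime below $v$.
\begin{enumerate}
\item $\cY_{\cO_v}$ is an integral canonical model.
\item For every test scheme $\cT/\cO_v$ with $e(\cT)<p/c$, every admissible morphism $\cT[1/p]\to\cY_{\cO_v}$ extends to $\cT$.
\item Suppose $Y$ is smooth, and let $\bL$ be a geometrically nonextendable $\ell$-adic local system on $\cY_{\cO_v}$ with $\ell\ne p$. Then $\cY_{\cO_v}$ is the only smooth model over $\cO_v$ which has a log smooth compactification and to which $\bL|_{Y_{E_v}}$ extends.
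\end{enumerate}
\end{theorem}

This follows from a more precise statement, in which $Y$ need not be defined over a number field.

\begin{theorem}\label{general}
Let $A\subset\bC$ be a finitely generated ring and $\cY$ a quasiprojective $A$-scheme such that $Y=\cY_\bC$ is normal and carries a large nonextendable complex local system. There are a nonzero $a\in A$ and a constant $c$ with the following property. Let $A[1/a]\to\cO$ be a homomorphism to an unramified base, $\cT/\cO$ a test scheme with $e(\cT)<p/c$, and $f:\cT[1/p]\to\cY_\cO$ an $\cO$-morphism. Then the following are equivalent:
\begin{enumerate}
\item $f$ extends to $\cT$;
\item $f$ is admissible;
\item $f$ is bounded.
\end{enumerate}
For any $\ell\neq p$ and any geometrically nonextendable $\ell$-adic local system $\bL$ on $\cY_\cO$, they are also equivalent to:
\begin{enumerate}\setcounter{enumi}{3}
\item $f^*\bL$ extends to $\cT$.
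\end{enumerate}
Such an $\bL$ exists when $\cO$ is strictly henselian.
\end{theorem}

\subsubsection{Applications}
On a Shimura variety of neat level, the local system attached to a faithful representation of the adjoint group is large and nonextendable. Its $\ell$-adic realizations extend to the model at almost all places \cite{KP}. We therefore recover \cite[Theorem 1.3]{BST}, now with ramified and non-smooth test schemes. The next two corollaries are immediate.

\begin{corollary}
Let $Y$ be a smooth projective variety over a number field $E\subset\bC$ such that $Y_\bC$ has a large complex local system. This holds, for instance, if $\pi_1(Y(\bC))$ is linear over $\bC$ and the universal cover is Stein. Then $Y$ has a smooth projective N\'eron model at almost all places.
\end{corollary}

\begin{corollary}
Theorem \ref{general} applies to the Stein factorization $Y$ of the period map of any polarizable integral variation of Hodge structures with torsion-free monodromy. If $Y$ is defined over a number field, it has integral canonical models at almost all places.
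\end{corollary}

Indeed, such a $Y$ is quasiprojective \cite{BBT1} and has a finite period map, so its local system is large and nonextendable (see \cite[\S2]{BST}). For variations of geometric origin, the existence of the models is \cite[Theorem 1.8]{BST}. More generally, every semisimple local system on a normal variety is, after a finite \'etale cover, pulled back from a variety to which Theorem \ref{general} applies \cite[Theorem 1.3]{BBT2}.

\subsection{Sharpness}
The bound on $e(\cT)$ is optimal up to the constant $c$. The example of Raynaud--Ogus--Gabber is an abelian scheme on the punctured spectrum of a regular local ring with $e=2p-2$ which does not extend \cite{VZ}. With Zarhin's trick, it gives an admissible morphism to a Siegel modular variety which does not extend.

One might hope to assume only that $Y$ has no rational curves, at least for projective $Y$. In the setting of Theorem \ref{general} this is false, as we show in Proposition \ref{kummer}. Our example is singular and is not defined over a number field, and we do not settle the question for smooth varieties or over number fields. As in \cite{BST}, the set of excluded primes is not effective.

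\subsection{An outline of the proof}
Monodromy at the boundary shows that admissible morphisms are bounded. If a bounded morphism does not extend, we obtain a blow-up $X$ of a two-dimensional regular local scheme and a map $X\to\cY$ which is nonconstant on some exceptional curve. We exclude this in three steps.
\begin{enumerate}
\item Non-abelian Hodge theory gives a complex variation of Hodge structures whose Griffiths bundle is positive on rational curves in the special fiber, for almost all $p$. The bundle need not be ample.
\item The reduction of this variation starts a Higgs--de Rham flow. The flow need not be periodic, so it gives no Fontaine--Laffaille structure on the variation, but it is bounded. Over the absolute integral closure of $X$, one step of the flow is Frobenius followed by a modification of bounded size. This bounds the exponent of the cohomology group that obstructs the construction of sections.
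\item The obstruction descends to a module over $k[[u]]$ which is killed by $u^{p-1}$ and carries a connection. Differentiating $p-1$ times removes it. The resulting sections force the Griffiths bundle to have degree zero on the exceptional curves.
\end{enumerate}

\subsection{Comparison with past work}
The treatment of the boundary, the use of stratified resolutions, and the plan of contracting exceptional curves by means of the Griffiths bundle come from \cite{BST}. Madapusi--Youcis \cite{MY} characterize integral canonical models of Shimura varieties using apertures. They prove a pointwise extension criterion for smooth test schemes, and a mapping property for normal test schemes in which an aperture is part of the data. Their method uses minuscule cocharacters. Related pointwise-to-global problems are studied by Gatine \cite{Gat}. Ramified regular test schemes were treated for abelian schemes by Vasiu--Zink \cite{VZ}, who obtain the better bound $e\le p-1$ in that case. Like them, we present a regular local ring as a quotient of a power series ring over $W(k)$.

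Higgs--de Rham flows were introduced by Lan--Sheng--Zuo \cite{LSZ2}, building on Ogus--Vologodsky \cite{OV}. We use Langer's results on them \cite{Lan}. Arapura \cite{Ara} used their boundedness to prove vanishing theorems. Lemma \ref{comparison} is a mod $p$ form of the relation between Faltings' crystalline functor and his $p$-adic Simpson correspondence \cite{Fal1,Fal2}. The division into abelian, non-archimedean and Hodge-theoretic cases in Section \ref{sec:curves} follows the work of Zuo \cite{Zuo} and Eyssidieux \cite{Eys}, in the quasiprojective form of Bakker--Brunebarbe--Tsimerman \cite{BBT2}.

\subsection{Outline}
Section \ref{sec:boundary} relates local systems to boundedness. Section \ref{sec:codim2} contains steps 2 and 3, and Section \ref{sec:curves} contains step 1. The main theorems are proved in Section \ref{sec:existence}, and the counterexample is in Section \ref{sec:kummer}.

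\subsection{Notation}
A \emph{filtered flat bundle of level $h$} is a vector bundle $V$ with an integrable connection and a Griffiths-transverse filtration by subbundles such that $F^0V=V$ and $F^{h+1}V=0$. Its \emph{Griffiths bundle} is $L(V)=\bigotimes_{i\ge1}\det F^iV$. The associated graded $\gr V$ is a Higgs bundle, whose field $\theta$ lowers the degree by one. A \emph{rational curve} is a nonconstant morphism from $\bP^1$, so rational curves are always complete.

\section{The extension property and the boundary}\label{sec:boundary}

In this section $A,\cY,Y$ are as in Theorem \ref{general}.

\subsection{Spreading out}\label{spread}
Let $A\subset A'\subset\bC$ with $A'$ finitely generated. After inverting an element, $A'$ is smooth over $A$, and the image of $\Spec A'$ contains some $\Spec A[1/a]$. Every homomorphism from $A[1/a]$ to a strictly henselian local ring then extends to $A'$. So we may enlarge $A$ freely when working over strictly henselian rings. We always take $A$ smooth over $\Z$.

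Fix an embedding $\cY\subset\bP^m_A$, and partition $Y$ into finitely many smooth irreducible locally closed subvarieties $Y_j$. Choose smooth projective varieties $\bar S_j$ and birational morphisms $q_j$ from $\bar S_j$ to the closure of $Y_j$ in $\bP^m$. We require that $q_j$ be an isomorphism over $Y_j$, and that the complement of $S_j=q_j^{-1}(Y)$ be a simple normal crossing divisor. After enlarging $A$, these spread out to $\cY_j$ and $\cS_j\subset\bar\cS_j$ with the same properties over $A$.

\subsection{Monodromy at the boundary}
The following argument is the one behind \cite[Lemma 2.4]{BST}.

\begin{lemma}\label{boundary}
Let $A\to B$ be a homomorphism to a regular domain of characteristic zero in which $\ell$ is invertible, and let $\bL$ be a geometrically nonextendable $\ell$-adic local system on $\cY_B$. Let $R$ be a discrete valuation ring over $B$ and $y\in\cY_B(\Frac R)$. If inertia acts on $y^*\bL$ through a finite group, then $y\in\cY_B(R)$.
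\end{lemma}
\begin{proof}
The point $y$ lies in some $\cY_j$, so it lifts to $\cS_j$ and extends to $\Spec R\to\bar\cS_{j,B}$. Suppose the closed point maps to a point $s$ lying on exactly $n\ge1$ branches of the boundary, with contact orders $a_1,\dots,a_n>0$.

The generic points of the branches have characteristic zero. By Abhyankar's lemma, the complement of the boundary in the strict henselization at $s$ has fundamental group $\prod_{\ell'}\Z_{\ell'}(1)^n$, where $\ell'$ runs over the primes invertible at $s$. Fix a generator of $\Z_\ell(1)$, and let $T_i$ be its action on $\bL$ through the $i$th factor. The hypothesis implies that $\prod T_i^{a_i}$ has finite order.

The boundary stratum through $s$ is smooth over $B$, so the same $T_i$ describe the local monodromy along a component of its geometric generic fiber. A curve in the geometric generic fiber meeting that component with contact orders $a_i$ then has finite local monodromy. Its map to $\cY$ does not extend across the puncture, which is a contradiction.
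\end{proof}

\subsection{Extending local systems}
For a related statement over number fields, see \cite[\S6]{Pet}.

\begin{lemma}\label{exists}
After enlarging $A$, there is a prime $\ell\in A^\times$ such that $\cY_\cO$ carries a geometrically nonextendable $\ell$-adic local system for every strictly henselian unramified base $\cO$ over $A$.
\end{lemma}
\begin{proof}
The monodromy of the given local system is defined over a finitely generated subring of $\bC$, which embeds in some $\Z_\ell$ \cite{Cas}. This gives a nonextendable $\Z_\ell$-local system $\bL$ on $Y$. We may treat the connected components of $Y$ separately. Let $Y'\to Y$ be a connected finite \'etale cover trivializing $\bL/\ell$.

Enlarge $A$ so that $\ell$ is invertible, $\cY$ is normal and flat, its smooth locus surjects onto $\Spec A$, and $Y'$ spreads out to a finite \'etale cover $\cY'$ of $\cY$. By generic base change \cite[Th\'eor\`eme 1.9]{Del}, we may also assume that the higher direct images of $\F_\ell$ under $\cY'\to\Spec A$ are lisse and commute with base change. Let $B$ be the strict henselization of $A$ at the closed point of $\cO$. Then $B$ maps to $\cO$ and embeds in $\bC$ over $A$.

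The scheme $\cY_B$ is normal and has a section. So each of its connected finite \'etale covers has geometrically connected generic fiber, and $\pi_1^{\mathrm{et}}(Y)\to\pi_1^{\mathrm{et}}(\cY_B)$ is surjective. We also have $H^*(\cY'_B,\F_\ell)\cong H^*(Y',\F_\ell)$. Hence the map from the pro-$\ell$ fundamental group of $Y'$ to that of $\cY'_B$ is bijective on $H^1(-,\F_\ell)$ and injective on $H^2(-,\F_\ell)$, and is therefore an isomorphism. It follows that the kernel of $\pi_1^{\mathrm{et}}(Y)\to\pi_1^{\mathrm{et}}(\cY_B)$ acts trivially on $\bL$, so $\bL$ extends to $\cY_B$. Its pull-back to $\cY_\cO$ is geometrically nonextendable, by Lemma \ref{boundary} applied to local rings of curves over an algebraic closure of $\Frac\cO$.
\end{proof}

\begin{corollary}\label{bounded}
In Theorem \ref{general}, for suitable $a$, each of (2) and (4) implies (3).
\end{corollary}
\begin{proof}
It suffices to test boundedness on strictly henselian $R$, and such a ring receives a map from $\cO^{\sh}$. For (4), apply Lemma \ref{boundary} with $B=\cO^\sh$. For (2), take $\bL$ on $\cY_{\cO^\sh}$ as in Lemma \ref{exists}. Each $\bL/\ell^n$ is defined over a finite \'etale extension of $\cO$, where its total space is a finite \'etale cover of $\cY_\cO$. By admissibility this cover splits over $\Frac R$, and Lemma \ref{boundary} applies again.
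\end{proof}

\section{Extension in codimension 2}\label{sec:codim2}

Let $k$ be an algebraically closed field of characteristic $p$, let $W=W(k)$, and let $\cS$ be a smooth $W$-scheme with special fiber $\cS_0$. Let $(R,\fm)$ be a complete regular local $W$-algebra of dimension two with residue field $k$. Fix regular parameters $u,t$ such that $p$ has finite valuation $e$ in $\cO_K=R/t$. Let $X\to\Spec R$ be an iterated blow-up at closed points. Write $U=\Spec R\setminus\{\fm\}\subset X$, and let $x:\Spec\cO_K\to X$ be the strict transform of $t=0$.

\begin{theorem}\label{codim2}
Let $V$ be a filtered flat bundle of level $h\ge1$ on $\cS$ whose reduction starts a bounded flow of level $h$. Let $g:X\to\cS$ be a $W$-morphism, and assume $p>2eh$.
\begin{enumerate}
\item Every element of $x^*g^*V$ is the value, at the generic point of $x$, of a section of $g^*V$ over $U$.
\item Suppose that on every exceptional curve $g^*\det V$ has degree zero and $g^*L(V)$ has nonnegative degree. Then $g^*L(V)$ has degree zero on every exceptional curve.
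\end{enumerate}
\end{theorem}

Bounded flows are defined in Definition \ref{flowdef}. We assume $X\neq\Spec R$, since otherwise there is nothing to prove.

\subsection{Higgs--de Rham flows}

\subsubsection{Flat bundles on thickenings}
Let $T$ be a $W$-scheme, $T_0\subset T$ a closed subscheme whose ideal $I$ satisfies $I^p=0$, and $T_0\to\cS$ a $W$-morphism. A flat bundle $V$ on $\cS$ defines a vector bundle $V(T)$ on $T$, functorially in these data. Locally $V(T)=\gamma^*V$ for a lift $\gamma:T\to\cS$. For a second lift $\gamma'$, the gluing map $\gamma'^*V\to\gamma^*V$ is
\begin{equation}\label{taylor}
\gamma'^*v\longmapsto\sum_{|J|<p}\gamma^*\bigl(\nabla(\partial)^Jv\bigr)\frac{\delta^J}{J!},\qquad \delta_i=\gamma'(y_i)-\gamma(y_i),
\end{equation}
where the $y_i$ are \'etale coordinates on $\cS$. The same construction applies to flat bundles on $\cS_0$ when $T$ is a $k$-scheme. For $T=\Spec\Lambda$ we write $V(\Lambda)$.

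\subsubsection{Exponential twists}
Let $(E,\theta)$ be a graded Higgs bundle on $\cS_0$ with degrees in $[0,h]$, where $h<p$. Let $\Lambda$ be a ring with an element $\lambda$ such that $\lambda^2=0$, $p\in\lambda\Lambda$, and $\lambda:\Lambda/\lambda\to\lambda\Lambda$ is bijective. Let $\gamma_0:\Spec\Lambda/\lambda\to\cS_0$ be any morphism of schemes. Since $k$ is perfect, $\gamma_0$ lifts locally to $\Spec\Lambda\to\cS$, and two lifts satisfy $\gamma'-\gamma=\lambda c$ for a section $c$ of $\gamma_0^*T_{\cS_0}$. Take one copy of $\gamma_0^*E$ for each local lift, and map the copy indexed by $\gamma'$ to the copy indexed by $\gamma$ by $\exp(\theta(c))$. The copies glue to a finite projective $\Lambda/\lambda$-module $E\{\Lambda,\lambda\}$. It is functorial, and it has a filtration with associated graded $\gamma_0^*E$.

Taking $(\Lambda,\lambda)=(\cO_\cS/p^2,p)$ and $\gamma_0$ the absolute Frobenius $F$ gives the \emph{inverse Cartier transform} $C^{-1}(E)$. In the copy indexed by the lift $\Phi(y_i)=y_i^p$, its connection is
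\begin{equation}\label{connection}
\nabla(\partial_i)=\nabla^{\mathrm{can}}(\partial_i)+y_i^{p-1}\Theta_i,\qquad\Theta_i=F^*(\theta(\partial_i)).
\end{equation}
By \cite{LSZ1} this is the functor of \cite{OV}, up to the sign of $\theta$. The sign is harmless, since $(E,\theta)\cong(E,-\theta)$ for graded $E$.

\begin{definition}\label{flowdef}
A \emph{flow of level $h$} is a sequence $V_0,V_1,\dots$ of filtered flat bundles of level $h$ on $\cS_0$ such that $V_{n+1}\cong C^{-1}(E_n)$ as flat bundles, where $E_n=\gr V_n$. It is \emph{bounded} if there is a line bundle $H$ on $\cS_0$ such that every $E_n\otimes H$ is globally generated.
\end{definition}

\begin{proposition}[Langer]\label{langer}
Suppose $\cS$ has a projective log smooth compactification $\bar\cS/W$. Let $\bar V_0$ be a logarithmic filtered flat bundle on $\bar\cS_0$ of level $h$ and rank $r\le h<p$. Assume its $\ell$-adic Chern classes vanish and $\gr\bar V_0$ is a slope semistable logarithmic Higgs bundle. Then $\bar V_0|_{\cS_0}$ starts a bounded flow of level $h$.
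\end{proposition}
\begin{proof}
By \cite[Theorem 1.5]{Lan} there is a sequence of logarithmic connections $\bar V_{n+1}=C^{-1}(\gr\bar V_n)$ with Griffiths-transverse filtrations such that each $\gr\bar V_n$ is torsion-free and semistable. If $\gr\bar V_n$ is locally free with vanishing Chern classes, then the Chern classes of $\bar V_{n+1}$, and hence of $\gr \bar V_{n+1}$, vanish. A semistable logarithmic Higgs sheaf of rank at most $p$ with vanishing Chern classes is locally free \cite[Theorem 2.2]{Lan}, and those of rank $r$ form a bounded family \cite[Theorem 1.2]{Lan}. Finally, deleting repeated steps in a filtration does not change the underlying Higgs bundle. So we may take each $\bar V_n$ with $n\geq 1$ to have level $r-1$.
\end{proof}

\subsection{Flows over absolutely integrally closed rings}
From now on we are in the situation of Theorem \ref{codim2}. Let $R^+$ be the integral closure of $R$ in an algebraic closure of $\Frac R$, and let $\bar W\subset R^+$ be the integral closure of $W$. For a normal domain $B\supset\bar W$ with algebraically closed fraction field, the $p$-adic completion $\hat B$ is perfectoid. Let $B^\flat$ be its tilt and $\varphi$ the Frobenius. For $b\in B$, write $b^\flat\in B^\flat$ for a compatible system of $p$-power roots of $b$. Fix $\varpi=(-p)^\flat\in\bar W^\flat$, together with compatible rational powers of $\varpi$, and put
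\[\xi=p+[\varpi],\qquad\cA(B)=W(B^\flat)/\xi^p.\]
Then $\cA(B)/\xi=\hat B$ and $\cA(B)/p=B^\flat/\varpi^p$. Frobenius is an isomorphism from $B/p=B^\flat/\varpi$ to $B^\flat/\varpi^p$.

Given a $W$-morphism $g:\Spec B\to\cS$, define
\[\D^+=V(\cA(B)),\qquad \D_n=V_n(B^\flat/\varpi^p),\qquad M_n=E_n\{B^\flat/\varpi^2,\varpi\}.\]
For $\D=\D^+$ or $\D_n$, let $\Fil\D$ be the submodule given locally by $\sum_{i=0}^h\xi^{h-i}\gamma^*F^i$. It contains $\xi^h\D$.

\begin{lemma}\label{comparison}
The following hold, functorially in $B$.
\begin{enumerate}
\item $\Fil\D$ is well defined, and $\Fil\D_n/\varpi\Fil\D_n\cong M_n$. The $\hat B$-module $M^+=\Fil\D^+/\xi\Fil\D^+$ is finite projective, and $M^+/p\cong M_0$.
\item $\D_{n+1}\cong\varphi^*M_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
We work locally and check that the isomorphisms do not depend on a lift $\gamma:\Spec W(B^\flat)\to\cS$ of $g$. For a second lift $\gamma'$, write $\delta_i=\gamma'(y_i)-\gamma(y_i)=\xi c_i$.

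(1) For $v\in F^i$, the map \eqref{taylor} sends $\xi^{h-i}\gamma'^*v$ to $\sum_J\xi^{h-i+|J|}\gamma^*(\nabla(\partial)^Jv)c^J/J!$. By Griffiths transversality it preserves $\Fil\D$. Since $h<p$, the rule $\xi^{h-i}\gamma^*v\mapsto v\bmod F^{i+1}$ identifies $\Fil\D/\xi\Fil\D$ with the pull-back of the associated graded bundle. The map induced by \eqref{taylor} on this quotient is $\exp(\theta(c))$. This gives all the assertions.

(2) Let $\Lambda=W_2(B^\flat)/[\varpi^p]$. It is flat over $\Z/p^2$ with reduction $B^\flat/\varpi^p$, and in $\Lambda$ we have
\[\varphi(\xi)=p,\qquad\xi^p=0.\]
We regard $g$, $\gamma$ and $\Phi$ as maps of rings, and form $E_n\{\Lambda,p\}$ with respect to $\gamma_0=\varphi\circ g$. The lift $\gamma$ indexes a trivialization of $M_n$, and $\varphi\circ\gamma$ indexes one of $E_n\{\Lambda,p\}$. Since $\varphi\gamma'(y_i)-\varphi\gamma(y_i)=p\varphi(c_i)$, the gluing maps correspond. Thus $\varphi^*M_n\cong E_n\{\Lambda,p\}$.

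On the other hand, $\gamma\circ F=\varphi\circ g$ modulo $p$, so functoriality gives $\gamma^*C^{-1}(E_n)\cong E_n\{\Lambda,p\}$. In the trivialization indexed by $\Phi$, the isomorphisms for $\gamma'$ and $\gamma$ differ by the value at $y_i=\gamma(y_i)$ of
\begin{equation}\label{exp}
\exp\Bigl(\sum_i\Theta_i\,\frac{(y_i+\delta_i)^p-y_i^p-\delta_i^p}{p}\Bigr),
\end{equation}
because $\delta_i^p=0$ in $\Lambda$. We must show that \eqref{exp} is the Taylor isomorphism \eqref{taylor} of the connection \eqref{connection}. The matrices $\Theta_i$ commute and have zero derivatives. So it suffices to prove the identity in $\Z_{(p)}[y,\delta,\Theta]/(\delta)^p$, with the $\Theta_i$ indeterminates, and we may invert $p$. There $\nabla(\partial_i)=G^{-1}\partial_iG$ with $G=\exp(\sum\Theta_iy_i^p/p)$. The Taylor series is therefore $G(y)^{-1}G(y+\delta)$, which equals \eqref{exp} modulo $(\delta)^p$.
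\end{proof}

\subsection{A bound on cohomology}
Choose an effective exceptional divisor $Z$ on $X$ with $\cO(-Z)$ ample. After replacing $Z$ by a multiple, we can choose sections $s_0,s_1\in H^0(X,\cO(-Z))\subset\fm$ as follows. The section $s_1$ vanishes along $x$, but not identically on any exceptional curve. The section $s_0$ is nonzero at the finitely many zeros of $s_1$ in the closed fiber, and at the finitely many points of $U$ of characteristic $p$. Then the affine opens $X_i$ on which $s_i$ generates $\cO(-Z)$ cover $X$, and $x\subset X_0$. The ideals $(s_0,s_1)$ and $(p,s_0)$ of $R$ are $\fm$-primary.

Let $B_0,B_1,B_{01}$ be the integral closures in $\Frac R^+$ of the coordinate rings of $X_0,X_1,X_0\cap X_1$. Put $w=s_1^\flat/s_0^\flat\in B_0^\flat$, which is a unit in $B_{01}^\flat$. By a \emph{system} $\cF$ we mean modules $\cF_0,\cF_1,\cF_{01}$ over $\cA(B_0),\cA(B_1),\cA(B_{01})$, with restriction maps $\cF_i\to\cF_{01}$. The objects $\hat B,\cA,\D^+,\D_n,M^+,M_n$ all define systems. For $\eta\in\Z[1/p]$, set
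\[H^0(\cF)=\cF_0\times_{\cF_{01}}\cF_1,\qquad H^1(\cF,\eta)=\cF_{01}/(\cF_0+[w^\eta]\cF_1).\]
The functor $H^1(-,\eta)$ is right exact. It is the \v Cech cohomology of $\cF$ twisted by $\cO(-\eta Z)$.

\begin{lemma}\label{acyclic}
We have $H^0(\cA)=\cA(R^+)$, and $H^1(\hat B,0)$ is killed by $[\varpi^b]$ for every $b>0$.
\end{lemma}
\begin{proof}
The morphism $(s_0:s_1):X\to\bP^1_R$ is finite. Hence $B_0$ is the integral closure of $R^+[s_1/s_0]$ in $R^+[1/(ps_0)]$, and similarly for $B_1$ and $B_{01}$. Their completions are therefore the values of $\cO^+$ on the rational subsets $|s_1|\le|s_0|$, $|s_0|\le|s_1|$ and $|s_0|=|s_1|$ of the affinoid perfectoid space $\Spa(\hat R^+[1/p],\hat R^+)$. On such a space $\cO^+$ is a sheaf with almost zero higher cohomology \cite[Theorem 6.3]{Scho}. This gives the second assertion and $H^0(\hat B)=\hat R^+$. The first assertion follows by filtering by powers of $\xi$.
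\end{proof}

Put $\epsilon=h/(p-1)$, so that $0<\epsilon<1$ and $h+\epsilon=p\epsilon$.

\begin{proposition}\label{vanishing}
For every $\eta>0$, the element $\kappa=\xi^h[\varpi^{p\epsilon}]$ kills $H^1(\D^+,\eta)$.
\end{proposition}
\begin{proof}
We first show, by descending induction on $n$, that $\varpi^\epsilon$ kills $H^1(M_n,p^n\eta)$.

For $n\gg0$ the number $p^n\eta$ is an integer, and $g^*E_n\otimes\cO(-p^n\eta Z)$ is globally generated on $X\otimes\F_p$, because the flow is bounded. The system $M_n$ has a finite filtration with associated graded $g^*E_n$. So Lemma \ref{acyclic} and right exactness show that every positive power of $\varpi$ kills $H^1(M_n,p^n\eta)$.

Assume the assertion for $n+1$, and let $\mathcal H=H^1(\Fil\D_{n+1},p^{n+1}\eta)$. By Lemma \ref{comparison}(1), $\varpi^\epsilon$ kills $\mathcal H/\varpi\mathcal H$. Thus $\varpi^\epsilon\mathcal H\subset\varpi^{1-\epsilon}\cdot\varpi^\epsilon\mathcal H$, and $\varpi^\epsilon\mathcal H=0$ since $\varpi$ is nilpotent. Multiplication by $\varpi^h$ on $\D_{n+1}$ factors through $\Fil\D_{n+1}$. Hence $\varpi^{h+\epsilon}=\varphi(\varpi^\epsilon)$ kills
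\[H^1(\D_{n+1},p^{n+1}\eta)\cong\varphi^*H^1(M_n,p^n\eta),\]
where we have used Lemma \ref{comparison}(2). As $\varphi:B^\flat/\varpi\to B^\flat/\varpi^p$ is an isomorphism, this proves the assertion for $n$.

The case $n=0$ says that for every $m\in M^+_{01}$ we can write
\[[\varpi^\epsilon]m=m_0+[w^\eta]m_1+[\varpi^{1-\epsilon}][\varpi^\epsilon]m'\]
with $m_i\in M_i^+$ and $m'\in M_{01}^+$. These modules are $p$-adically complete, so iterating shows that $[\varpi^\epsilon]$ kills $H^1(M^+,\eta)$. The $\xi$-adic filtration of $\Fil\D^+$ has at most $p$ nonzero graded pieces, each a quotient of $M^+$. Hence $[\varpi^{p\epsilon}]$ kills $H^1(\Fil\D^+,\eta)$. Finally, multiplication by $\xi^h$ on $\D^+$ factors through $\Fil\D^+$.
\end{proof}

Choose a prime of $B_0$ above the generic point of $x$. It gives a surjection $\bar x:B_0\to\cO_{\bar K}$ extending $x$, and $w(\bar x)=0$.

\begin{corollary}\label{sections}
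For $\eta>0$ put $\kappa_\eta=\kappa\,[s_0^\flat(\bar x)^{2\eta}]$. For every $m\in V(\cA(\cO_{\bar K}))$ there is $s\in H^0(\D^+)$ with $s(\bar x)=\kappa_\eta m$.
\end{corollary}
\begin{proof}
Lift $m$ to $\tilde m\in V(\cA(B_0))$. By Proposition \ref{vanishing}, $\kappa[w^{-\eta}]\tilde m=m_0+[w^\eta]m_1$ with $m_i\in V(\cA(B_i))$. Over $B_{01}$ we then have
\[[(s_0^\flat)^{2\eta}]\bigl(\kappa\tilde m-[w^\eta]m_0\bigr)=[(s_1^\flat)^{2\eta}]m_1.\]
The two sides define the required section.
\end{proof}

\subsection{Descent}
Let $\fS=W[[u,t]]$. The kernel of $\fS\to R$ is generated by an element $d\equiv p\bmod(u,t)$. For $1\le N\le p$, put $\fS_N=\fS/d^N$ and let $U_N$ be its punctured spectrum. Then $U_N$ is a thickening of $U$, and $\Spec\fS_N/t$ is a thickening of $x$. Define
\[D_N=\Gamma(U_N,V(U_N)),\qquad P_N=V(\fS_N/t).\]
Let $D'_N$ be the image of the restriction map $D_N\to P_N[1/p]$. Theorem \ref{codim2}(1) says that $P_1\subset D_1'$.

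The elements $u,t$ form a $p$-basis of $k[[u,t]]$, so $W[u,t]\to\fS$ is formally \'etale modulo every power of $p$. Hence $\fS\to\hat R^+$ has a unique lift $\fS\to\cA(R^+)$ with $u\mapsto[u^\flat]$ and $t\mapsto[t^\flat]$. The image of $d$ is a multiple of $\xi$. It is a unit multiple, because $\cA(R^+)$ is local and both elements map to $p$ under $\cA(R^+)\to W/p^p$.

Finite normal extensions of $R$ are Cohen--Macaulay, hence flat. So $R^+$ and its completion $\hat R^+$ are flat over $R$. By the local criterion for flatness, $\cA(R^+)$ is flat over $\fS_p$. In the same way, $\cA(\cO_{\bar K})$ is flat over $\fS_p/t$.

\begin{lemma}\label{descent}
We have $u^{p-1}P_p\subset pP_p+D'_p$.
\end{lemma}
\begin{proof}
We first show that each $s\in H^0(\D^+)$ comes from $D_p\otimes_{\fS_p}\cA(R^+)$. For $B=B_0,B_1,B_{01}$, the map $\Spec\hat B[1/p]\to X$ factors through $U$. By functoriality, $V(\cA(B))[1/p]=D_p\otimes\cA(B)[1/p]$. Since $D_p[1/p]$ is finite projective, Lemma \ref{acyclic} gives $p^ns=s'$ for some $n$ and some $s'\in D_p\otimes\cA(R^+)$.

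Now restrict to $B'=B_0[1/s_0]=R^+[1/s_0]$. Here $V(\cA(B'))=D_p\otimes\cA(B')$, and $\cA(B')/p^n$ is the localization of $\cA(R^+)/p^n$ at a lift $\tilde s_0\in\fS$ of $s_0$. So $s'$ vanishes in $(D_p/p^n\otimes\cA(R^+))[1/\tilde s_0]$. The module $D_p/p^n$ embeds in $\Gamma(U_p,V(U_p)/p^n)$, on which $\tilde s_0$ is invertible because $(p,s_0)$ is $\fm$-primary. By flatness, $\tilde s_0$ is a nonzerodivisor on $D_p/p^n\otimes\cA(R^+)$. Thus $p^n$ divides $s'$, as claimed.

Let $Q=(P_p+D_p')/D_p'$. Evaluate at $\bar x$ the sections given by Corollary \ref{sections}. By what we have just proved and by flatness, $\kappa_\eta$ kills $Q\otimes\cA(\cO_{\bar K})$. Write $Q/p=\bigoplus k[[u]]/u^{a_i}$, and normalize valuations by $v(p)=v(\varpi)=1$. Then $v(u^\flat)=1/e$, and reducing modulo $p$ gives
\[a_i\le e\bigl(h+p\epsilon+2\eta\,v(s_0(x))\bigr).\]
Here $s_0(x)\ne0$, and $\eta>0$ is arbitrarily small. Since $2eh\le p-1$, we obtain
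\[a_i\le eh\,\frac{2p-1}{p-1}\le p-\frac12.\]
The $a_i$ are integers, so $a_i\le p-1$.
\end{proof}

\subsection{Proof of Theorem \ref{codim2}}
For $2\le N\le p$, the ring $\fS_{N-1}[\tau]/\tau^2$ is a thickening of $R$ whose ideal $(d,\tau)$ has vanishing $N$th power. Consider the two maps $b\mapsto b$ and $b\mapsto b+\tau\,\partial b/\partial u$ from $\fS_N$ to this ring. The difference of the two pull-backs defines an operator $\nabla_u:D_N\to D_{N-1}$ satisfying the Leibniz rule. The same construction modulo $t$ gives a compatible operator $\nabla_u:P_N\to P_{N-1}$. In particular, $\nabla_uD'_N\subset D'_{N-1}$.

We show by descending induction on $N$ that
\begin{equation}\label{induction}
u^{N-1}P_N\subset pP_N+D'_N.
\end{equation}
For $N=p$ this is Lemma \ref{descent}. Assume it for some $N\ge2$. Let $m\in P_N$ have image $\bar m\in P_{N-1}$. Applying $\nabla_u$ to $u^{N-1}m$ gives
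\[(N-1)u^{N-2}\bar m+u^{N-1}\nabla_um\in pP_{N-1}+D'_{N-1}.\]
The second term lies in $pP_{N-1}+D'_{N-1}$ by \eqref{induction}, since $P_N\to P_{N-1}$ is surjective. As $N-1$ is a unit, we obtain \eqref{induction} for $N-1$. The case $N=1$ and Nakayama's lemma give $P_1\subset D'_1$. This proves (1).

For (2), consider the line bundle $\bigotimes_{i=1}^h g^*\det(V/F^iV)$. It is trivial on $U$, so it has the form $\cO_X(\Delta)$ with $\Delta$ exceptional, and its sections over $U$ are the $R$-multiples of the rational section $1$. Taking exterior and tensor products of the sections given by (1), we find a section over $U$ whose value generates $x^*\cO_X(\Delta)$. Hence $\Delta\cdot x\le0$.

On the other hand, $-\Delta$ has the same degrees on exceptional curves as $g^*L(V)$, so it is nef. The exceptional fiber is connected and has negative definite intersection form. Therefore either $\Delta=0$, or $\Delta$ is effective and its support is the whole exceptional fiber. The second case would give $\Delta\cdot x>0$. So $\Delta=0$.\qed

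\section{Rational curves in the special fiber}\label{sec:curves}

Any finite collection of complex varieties, morphisms and bundles has a model over a finitely generated ring $A\subset\bC$. We say that a property holds \emph{for general specializations} if $A$ can be chosen so that the property holds after every base change from $A$ to an algebraically closed field $k$. This is preserved by enlarging $A$.

In this section a \emph{variation} is a polarizable complex variation of Hodge structures with quasi-unipotent local monodromy. We view it as an algebraic filtered flat bundle \cite{Schm}, indexed so that $F^0$ is the whole bundle.

\begin{theorem}\label{positive}
Let $S$ be a smooth connected quasiprojective complex variety, and let $q:S\to Y$ be a morphism to a variety with a large local system. Then there is a variation $V$ on $S$ with the following property. For general specializations, $L(V)$ has nonnegative degree on every rational curve in $S_k$, and positive degree on those not contracted by $q$.
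\end{theorem}

\subsection{Results from Hodge theory}
Let $F$ be a smooth connected quasiprojective complex variety. Write $\Ch_n(F,r)$ for the character variety of rank $r$ local systems whose local monodromies at infinity have eigenvalues in $\mu_n$. It is an affine $\Q$-scheme, and it is functorial for pull-back. We use the following five results.

\begin{enumerate}
\item[(H1)] Representations with quasi-unipotent local monodromy are Zariski dense in $\mathrm{Hom}(\pi_1(F),\GL_r(\bC))$ \cite[Theorem 1.3]{EK}.

\item[(H2)] Every connected component of $\Ch_n(F,r)(\bC)$ contains the local system of a variation \cite[Theorem 10.5 and its proof]{Moc}. The deformation used there rescales the Higgs field, and it stays in $\Ch_n(F,r)$. Indeed, the residues of the Higgs field are nilpotent in this case, so the eigenvalues of local monodromy depend only on the parabolic weights.

\item[(H3)] For a polarizable integral variation of Hodge structures on $F$, some positive power of the Griffiths bundle is $\alpha^*\cO(1)$ for a morphism $\alpha:F\to\bP^m$, which is constant only if the monodromy is finite \cite[Theorem 1.1]{BBT1}.

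\item[(H4)] After passing to a finite \'etale cover of $F$, a semisimple local system on $F$ is the pull-back of a large local system on a normal quasiprojective variety, along a dominant morphism with connected general fiber \cite[Theorem 1.3]{BBT2}.

\item[(H5)] Fix $r$, $n$ and a finite place $v$ of $\bar\Q$. There are a dominant rational map $\sigma$ on $F$ with connected general fiber, and finitely many symmetric differentials on $F$ of positive degree, with the following properties. Every semisimple $\bar\Q$-local system in $\Ch_n(F,r)$ is $v$-adically bounded on the general fiber of $\sigma$. At a general point of $F$, the common zeros of the differentials in the tangent space are exactly the vectors tangent to that fiber. This is the algebraic integrability of the Katzarkov--Zuo foliation \cite[Theorem 1.10]{BBT2}, for the set of all semisimple local systems in $\Ch_n(F,r)$.
\end{enumerate}

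\begin{lemma}\label{integral}
The conclusion of (H3) holds for any variation whose local system is the complexification of a $\Z$-local system $\V$.
\end{lemma}
\begin{proof}
Let $V$ be the variation and $\psi$ its flat hermitian form. The forms defined over $\Q(i)$ are dense among the flat hermitian forms on $\V_\bC$. Such a form close to $\psi$ equals $\psi(b\,\cdot,b\,\cdot)$ for a flat automorphism $b$, namely the square root of a self-adjoint operator close to the identity. Transporting the Hodge decomposition by $b$, we may assume that $\psi$ is defined over $\Q(i)$. Then $\V\otimes\Z[i]$, with the real part of $\psi$, is a polarizable integral variation whose complexification is $V\oplus V^\vee$. Since $\det V$ is torsion, its Griffiths bundle is $L(V)^{2}$ up to torsion.
\end{proof}

\subsection{A dichotomy}

\begin{lemma}\label{dichotomy}
After replacing $F$ by a connected finite \'etale cover, one of the following holds.
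\begin{enumerate}
\item[(I)] There are a nonconstant morphism $\alpha:F\to F_1$ and a dense open $F^\circ\subset F$ such that, for general specializations, $\alpha$ contracts every rational curve meeting $F^\circ_k$.
\item[(II)] Every finite index subgroup of $\pi_1(F)$ has finite abelianization, and every $\bar\Q$-local system on $F$ with quasi-unipotent local monodromy has algebraic integer traces.
\end{enumerate}
\end{lemma}
\begin{proof}
If some finite \'etale cover has positive first Betti number, its Albanese morphism to a semiabelian variety satisfies (I). Assume this is not the case and that (II) fails. Then some semisimple representation over a number field, with quasi-unipotent local monodromy, is unbounded at a finite place $v$. After passing to a cover, its Zariski closure is connected, and it is semisimple by our assumption. The projection to some absolutely simple adjoint factor $G$ is still unbounded. Let $\rho$ be the resulting representation on $\Lie G$. Its image is a Zariski dense unbounded subgroup $\Gamma\subset G(K)$, for some local field $K$. These properties persist on finite covers.

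We claim that $\Gamma$ has no nontrivial bounded normal subgroup. Such a subgroup would be Zariski dense, so it would act absolutely irreducibly on $\Lie G$. Its $\cO_K$-span would then be a lattice in $\End(\Lie G)$ normalized by $\Gamma$, and $\Gamma$ would be bounded.

By (H4) we may assume that $\rho$ descends along a dominant morphism $\alpha:F\to F_1$ to a large local system. Here $\dim F_1>0$, since $\Gamma$ is infinite. Let $F_2\to F_1$ be a resolution. On $F_2$ the local system has monodromy group $\Gamma$. Its local monodromy is quasi-unipotent, since every divisorial valuation of $\bC(F_2)$ extends to one of $\bC(F)$. Apply (H5) to $F_2$. The monodromy group of the general fiber of $\sigma$ is bounded and normal in $\Gamma$, hence trivial. By largeness that fiber is a point. So there are symmetric differentials on $F_2$ with no common nontrivial zero in any tangent space over some dense open $F_2^\circ$. We may assume that $F_2^\circ$ maps isomorphically to an open subset of $F_1$.

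These properties spread out. If a rational curve in $F_{2,k}$ met $F^\circ_{2,k}$, the normalization of its image would be a generically immersive map from $\bP^1$. One of the differentials would pull back to a nonzero symmetric differential on $\bP^1$, which is impossible. Since $F_2\to F_1$ is proper, (I) holds with $F^\circ=\alpha^{-1}(F_2^\circ)$.
\end{proof}

\subsection{Proof of Theorem \ref{positive}}
Say that a variation on $S$ is \emph{of rational type} if, in some $\Ch_n(S,r)(\bC)$, it lies in the same connected component as a $\Q$-local system. Such variations are closed under direct sums, and $L(V\oplus V')=L(V)\otimes L(V')$. We prove the following for every closed subvariety $Z\subset S$.
\begin{enumerate}
\item[(a)] For every $V$ of rational type, $L(V)$ is nonnegative on the rational curves in $Z_k$, for general specializations.
\item[(b)] For some $V$ of rational type, $L(V)$ is positive on the rational curves in $Z_k$ not contracted by $q$, for general specializations.
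\end{enumerate}
We prove (a) for all $Z$ first and then (b), each by induction on $\dim Z$. Once (a) is known, we may use different variations for finitely many different classes of curves in (b), and then take their direct sum.

We may assume that $Z$ is irreducible of positive dimension. Let $F\to Z$ be a resolution followed by a cover as in Lemma \ref{dichotomy}. Since $\bP^1_k$ is simply connected, the rational curves meeting a fixed dense open subset of $Z$ lift to $F_k$. The other curves are covered by the inductive hypothesis.

\begin{claim}
Let $\alpha:F\to F_1$ be a nonconstant morphism. Then the assertion being proved holds for the curves which have a lift contracted by $\alpha$.
\end{claim}
\begin{proof}
We may assume that $\alpha$ is dominant. Choose $A$ over which the varieties and maps so far have models. We also require that a smooth compactification $\bar S$ of $S$, and line bundles generating its N\'eron--Severi group, be defined over $A$. Algebraic equivalence persists for general specializations. So in computing degrees we may replace any line bundle on $S$ by one defined over $A$.

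Choose $y\in F_1(\bC)$ lying over the generic point of the $A$-model $\cF_1$ of $F_1$. The image of $\alpha^{-1}(y)$ in $Z$ has smaller dimension than $Z$. By induction, the assertion holds for this image over a finitely generated ring $A'\supset A$ over which $y$ is defined. The map $y:\Spec A'\to\cF_1$ is dominant, so its image contains a dense open subset. Every geometric point of that subset is a specialization of $y$, so the assertion holds for the curves in the fibers above it. After localizing $A$, the remaining fibers map into the model of a proper closed subvariety of $Z$, where induction applies again.
\end{proof}

In case (I), the claim and the inductive hypothesis for the image of $F\setminus F^\circ$ prove both (a) and (b).

Suppose we are in case (II). The coordinate ring of $\Ch_n(F,r)$ is generated by traces, and they take only integral values on $\bar\Q$-points. So $\Ch_n(F,r)$ is finite for all $n$ and $r$. If $V$ is of rational type, then $V|_F$ therefore has the same character as a $\Q$-local system, and its traces are integers. Being semisimple, it is the complexification of a $\Z$-local system. By Lemma \ref{integral}, a positive power of $L(V)|_F$ is $\alpha_V^*\cO(1)$ for a morphism $\alpha_V:F\to\bP^m$. This proves (a).

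For (b), we may assume that $q$ is nonconstant on $F$. By the claim, it suffices to find $V$ of rational type with $\alpha_V$ nonconstant. Note that in case (II) every virtually solvable quotient of $\pi_1(F)$ is finite. Let $\rho$ be the monodromy on $S$ of the large local system, and let $r$ be its rank. Then $\rho(\pi_1(F))$ is infinite, so it is not virtually abelian.

By Jordan's theorem there is an integer $J>0$ such that every finite subgroup of $\GL_r(\bC)$ satisfies the law $[a^J,b^J]=1$. A linear group satisfying this law is virtually abelian, as one sees from its Zariski closure. So the law fails for $\rho|_{\pi_1(F)}$. By (H1) it also fails on $\pi_1(F)$ for some representation $\rho'$ of $\pi_1(S)$ with quasi-unipotent local monodromy, and we may take $\rho'$ to be defined over a number field. Then $\rho'|_{\pi_1(F)}$ has infinite image. So does its semisimplification, since otherwise the image would be virtually unipotent.

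Restrict the scalars of $\rho'$ to $\Q$, and deform the result to a variation $V$ by (H2). The character on $F$ does not change, so $V|_F$ has infinite monodromy. Hence $\alpha_V$ is nonconstant. This proves (b), and the case $Z=S$ is the theorem.\qed

\section{Existence of integral canonical models}\label{sec:existence}

\subsection{Proof of Theorem \ref{general}}
Clearly (1) implies (2) and (4). By Lemma \ref{exists} and Corollary \ref{bounded}, it remains to show that bounded morphisms extend.

For each $q_j:S_j\to Y$ of \S\ref{spread}, take a variation as in Theorem \ref{positive}. Its pull-back $V^j$ to a suitable finite \'etale cover $S'_j\to S_j$ has unipotent local monodromy. Choose a projective log smooth compactification of $S_j'$. The canonical extension of $V^j$ is a logarithmic filtered flat bundle \cite{Schm} with vanishing rational Chern classes \cite[Appendix B]{EV}, and its associated graded Higgs bundle is slope semistable \cite{Moc}. Let $h\ge1$ bound the ranks and levels of all the $V^j$, and put $c=2h$.

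Enlarge $A$ so that these objects spread out and the conclusion of Theorem \ref{positive} holds at all geometric points. By openness of semistability, we may also assume that on every geometric fiber the Higgs bundles are semistable with vanishing Chern classes. Then Proposition \ref{langer} applies to $V^j$ over every point $A\to W(k)$ with $k$ algebraically closed and $p>c$.

Let $f:\cT[1/p]\to\cY_\cO\subset\bP^m_\cO$ be bounded, and let $R$ be a local ring of $\cT$ with residue characteristic $p$. Since $R$ is factorial, $f$ is given by elements $f_0,\dots,f_m\in R$ with no common factor. The ideal $I$ which they generate contains a power of $p$. It suffices to show that $I=R$. Indeed, $f$ then extends to $\Spec R\to\bP^m_\cO$, and boundedness, applied to a discrete valuation ring dominating $R$, shows that the extension lands in $\cY_\cO$.

Suppose $I\ne R$. After localizing at a minimal prime of $I$, we may assume that $I$ is $\fm$-primary, and then $n=\dim R\ge2$. Let $e\le e(\cT)$ be the order of $p$ in $R$. Pass to a flat local extension in which $\fm$ generates the maximal ideal, so that $R$ becomes complete with algebraically closed residue field $k$. This preserves regularity and the numbers $n$ and $e$. The map $\cO\to R$ factors through $W=W(k)$, and by \S\ref{spread} all our data specialize to $W$.

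Choose regular parameters $u,t,t_3,\dots,t_n$ such that $u^e$ occurs in the initial form of $p$, and replace $R$ by $R/(t_3,\dots,t_n)$. Now $R$ is as in Section \ref{sec:codim2}, the ideal $I$ is still $\fm$-primary, and $p>2eh$.

The generic point of $\Spec R$ maps to some stratum $\cY_j$, so it lifts to $\cS_j$. By elimination of indeterminacy, there are an iterated blow-up $X\to\Spec R$ at closed points, on which $I$ becomes invertible, and a morphism $X\to\bar\cS_{j,W}$ lifting $f$. Every local ring of $X$ with residue characteristic $p$ is dominated by a discrete valuation ring of $\Frac R$. By boundedness, $X$ therefore maps into $\cS_{j,W}$. Since $X$ is simply connected, this map lifts to $g:X\to\cS'_{j,W}$.

The exceptional curves of $X$ are copies of $\bP^1_k$. On each of them $g^*\det V^j$ has degree zero, and $g^*L(V^j)$ has nonnegative degree by Theorem \ref{positive}. By Theorem \ref{codim2}(2), the latter degrees are all zero. By Theorem \ref{positive} again, every exceptional curve is contracted in $\bP^m$. But the pull-back of $\cO(1)$ is $I\cO_X$, the ideal of a nonzero exceptional divisor, and such a divisor has negative self-intersection. This is a contradiction.\qed

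\subsection{Proof of Theorem \ref{main}}
Increase $N$ so that $\cY$ is quasiprojective, normal and flat. If $Y$ is smooth, arrange also that $\cY$ is smooth with a log smooth compactification. Theorem \ref{general} with $A=\cO_E[1/N]$ gives (2). Smooth test schemes have $e\le1$, so (1) follows for $p>c$, using \cite[Lemma 2.14]{BST} for the uniform resolution.

For (3), let $\cY'$ be a second such model. By Theorem \ref{general}, the identity of the generic fiber extends to $\psi:\cY'\to\cY_{\cO_v}$. The proof of Lemma \ref{boundary} applies to the compactification of $\cY'$, and shows that $\psi$ satisfies the valuative criterion of properness at generic points. So $\psi$ is proper and birational. After an unramified extension we may assume that $Y$ is geometrically connected, and then the special fiber of $\cY'$ is irreducible. It surjects onto the special fiber of $\cY_{\cO_v}$, so $\psi$ contracts no divisor. Since the target is regular, $\psi$ is an isomorphism.\qed

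\section{Varieties without rational curves}\label{sec:kummer}

Let $\Spec A$ be a connected nonempty affine open subset of the moduli scheme over $\Z[\zeta_3,1/6]$ of principally polarized abelian threefolds with level $3$ structure. Fix an embedding $A\subset\bC$. Let $\cJ/A$ be the universal abelian scheme, and put $\cY=\cJ/\{\pm1\}$. By a theorem of Pirola \cite{Pir}, the normal projective variety $\cY_\bC$ contains no rational curve.

\begin{proposition}\label{kummer}
For every nonzero $a\in A$ and all sufficiently large $p$, there are an injective homomorphism $A[1/a]\to W=W(\bar\F_p)$, a smooth $W$-scheme $\cT$, and a $W$-morphism $\cT[1/p]\to\cY_W$ which does not extend to $\cT$.
\end{proposition}

Since $\cY$ is proper, this morphism is bounded.

\begin{proof}
The isogeny class of the cube of an elliptic curve over $\bar\Q$ is Zariski dense in moduli. Reducing a suitable member, we find for all large $p$ a point $A[1/a]\to k=\bar\F_p$ and a nonzero homomorphism $\alpha:C\to\cJ_k$ from an elliptic curve. Lift this point to $W$ by sending \'etale coordinates to algebraically independent elements. The lift is injective.

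Write $C$ as $z^2=\prod_{i=1}^4(s-b_i)$ with the $b_i\in W$ distinct modulo $p$, taking a branch point as origin. Let $X$ be the blow-up of $\Spec W[[t]]$ at its closed point. Let $X'\to X$ be the normalized double cover $z^2=\prod(t-pb_i)$, with involution $\iota$. It is branched along four disjoint sections, and the preimage of the exceptional line is $C$. The ideal $I$ of $C$ satisfies $\deg I/I^2=2$.

The obstructions to extending $\alpha$ to the infinitesimal neighborhoods of $C$ lie in the groups $H^1(C,I^n/I^{n+1})\otimes\Lie\cJ_k$ for $n\ge1$, and these vanish. By Grothendieck's existence theorem, $\alpha$ extends to a $W$-morphism $\tilde\alpha:X'\to\cJ_W$. The morphism $\tilde\alpha-\tilde\alpha\circ\iota$ is anti-invariant and restricts to $2\alpha$ on $C$. It therefore descends to a morphism $X\to\cY_W$ which is nonconstant on the exceptional line.

By Artin approximation, there is also such a morphism on the blow-up of an \'etale neighborhood $\cT$ of the point $(p,t)$ in $\mathbb{A}^1_W$. If its restriction to $\cT[1/p]$ extended to $\cT$, it would contract the exceptional line.
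\end{proof}

\end{document}
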